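\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sF}{\mathsf F}
\newcommand{\bx}{\mathbf x}
\newcommand{\bk}{\mathbf k}
\newcommand{\bp}{\mathbf p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{prop}{Proposition}[section]
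\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{From ABC to the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the particle exchange model on a ring of $N$ sites, in equilibrium and with asymmetry $N^{-\gamma}$. For three species of equal density and $\gamma\ge1/2$, Cannizzaro, Gon\c calves, Misturini and Occelli proved that its normal modes converge to stochastic Burgers or Ornstein--Uhlenbeck equations. We treat the whole range $0<\gamma\le1/2$, for any number of species, any densities and any external fields. For $\gamma<1/2$, each self-coupled mode converges on the time scale $N^{3/2+\gamma}$ to the stationary periodic KPZ fixed point, each other mode converges on the time scale $N^2$ to an Ornstein--Uhlenbeck process, and the limits are independent. Convergence is in the sense of finite-dimensional distributions. The main tool is a compact operator which commutes with the stochastic Burgers semigroup and gives regularity estimates that are uniform in the coupling constant.
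\end{abstract}

\section{Introduction}

The fluctuations of a driven one-dimensional system with several conservation laws are expected to separate into travelling modes. According to nonlinear fluctuating hydrodynamics (NLFH) \cite{Sp}, every mode which is coupled to itself belongs to the KPZ universality class. In this article we prove this prediction for a family of lattice gases whose asymmetry is an arbitrarily small negative power of the system size. We begin with the case of one conserved quantity, which explains the time scales.

\subsection{One conservation law}

Take the exclusion process on $N$ sites with asymmetry $N^{-\gamma}$. In diffusive units, its density fluctuations are formally described by the stochastic Burgers equation (SBE) with coupling constant of order $N^{1/2-\gamma}$. For $\gamma>1/2$ the coupling disappears, and the limit is an Ornstein--Uhlenbeck (OU) process. For $\gamma=1/2$ the limit is the SBE \cite{BG,GJ,GP18}. For $\gamma<1/2$ the coupling diverges and the relevant time becomes $N^{3/2+\gamma}$. The expected limit is then the KPZ fixed point \cite{MQR}, in its periodic version.

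On the line, the KPZ equation converges to the fixed point \cite{QS,V} and to the directed landscape \cite{W}. The periodic fixed point was constructed by Baik, Liao and Liu \cite{BLL}. Aggarwal, Corwin and Schmid \cite{ACS} constructed the periodic directed landscape and proved convergence for periodic ASEP with fixed asymmetry.

\subsection{Several conservation laws and the particle exchange model}

In the particle exchange model each site carries one particle. Neighbours of species $\mathsf a,\mathsf b$ swap at rate $1+\frac12N^{-\gamma}(E_{\mathsf a}-E_{\mathsf b})$. Our starting point is the main theorem of Cannizzaro, Gon\c calves, Misturini and Occelli \cite{CGMO}. It concerns three species of density $1/3$ and $\gamma\ge1/2$. It states that the two normal modes converge to SBE or OU equations which interact only through their total masses. The first open problem listed there is to leave the diffusive time scale and cover every $\gamma>0$.

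Uncoupled SBE limits have since been obtained for the ABC model with long jumps \cite{CCGO} and for an exclusion process conserving mass and energy \cite{DS}. Coupled equations arise when the velocities coincide \cite{BFS}. In all these works the effective coupling stays bounded. The results we know beyond that regime concern exactly solvable systems, such as the Arndt--Heinzel--Rittenberg model \cite{CGHS} and coloured ASEP \cite{ACH,FG}.

\subsection{Our contribution}

We prove that for every $\gamma\in(0,1/2]$ the normal modes are asymptotically distributed as independent solutions of the SBE with couplings of order $N^{1/2-\gamma}$. The approximation is uniform up to microscopic times of order $N^2$. We also prove that the stationary periodic SBE converges to the periodic KPZ fixed point as its coupling diverges. Together, these results solve the above problem of \cite{CGMO} at the level of finite-dimensional distributions. They also remove the restrictions on the densities and on the number of species. No integrability of the particle system is used. We do not prove tightness in path space, and we do not treat $\gamma=0$ or the infinite lattice.

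The proof inserts a solution of the backward equation of the SBE into the backward equation of the particle system, and closes with an energy estimate. The use of energy estimates to compare semigroups on the KPZ time scale is due to Quastel and Sarkar \cite{QS}. Our two processes have different state spaces, so we compare them in Fock space. There we rely on the description of the Burgers generator by Gubinelli and Perkowski \cite{GP20}, and on a removal of the exclusion rule in the spirit of \cite{LQSY}.

Each error in this comparison gains a power of $N^{-\gamma}$ and loses a power of the chaos degree. The degree must therefore be controlled uniformly in the coupling. We do this with an integral operator whose kernel is the free energy of a sum of two Brownian bridges. It commutes with the Burgers semigroup, much as a transfer matrix commutes with a Hamiltonian. Pairs of independent bridges and time reversal were used in \cite{DGK} to study the variance of the periodic KPZ equation. We are not aware of an earlier use of the commutation relation. The same kernel satisfies an exact identity under deformations of the circle. This allows us to replace the Riemann--Lebesgue argument of \cite{CGMO} by a quantitative corrector.

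\subsection{Outline}

Section~\ref{s:res} contains the results and Section~\ref{s:gen} the algebra of the two generators. Section~\ref{s:proof} derives the main theorems from two propositions and from Theorem~\ref{t:SBE}. The commuting operator is constructed in Section~\ref{s:Q}, and the two propositions are proved in Sections~\ref{s:cross} and~\ref{s:excl}. Appendix~\ref{a:mode} describes the normal modes. Appendix~\ref{a:fp} treats the strong coupling limit of the SBE.

\section{Statement of Results}\label{s:res}

\subsection{The model}

Fix $d\ge1$, a probability vector $\rho$ on $\{0,\dots,d\}$ with positive entries, and real numbers $E_0,\dots,E_d$. Only differences of the $E_{\mathsf a}$ matter, so we assume $\sum\rho_{\mathsf a}E_{\mathsf a}=0$. Fix $\gamma\in(0,1/2]$ and set
\[
\eps=N^{-\gamma},\qquad \lambda=\eps\sqrt N\ge1 .
\]
Let $\T_N=\Z/N\Z$. For $N$ large, $\eta_t$ is the Markov chain on $\{0,\dots,d\}^{\T_N}$ with generator
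\[
L_Nf=N^2\sum_{x\in\T_N}\Big(1+\frac\eps2\big(E_{\eta(x)}-E_{\eta(x+1)}\big)\Big)\nabla_xf,
\qquad \nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta).
\]
Here $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. The chain starts from the invariant measure $\nu=\rho^{\otimes\T_N}$.

\subsection{Fluctuation fields}

Compress multiplication by $E$ to the centred functions in $L^2(\rho)$. Let $\phi_1,\dots,\phi_d$ be a real orthonormal eigenbasis of this symmetric operator. Then
\begin{equation}\label{e:modes}
E\phi_\alpha=v_\alpha\phi_\alpha+g_\alpha,\qquad E=\sum_\alpha g_\alpha\phi_\alpha
\end{equation}
for constants $v_\alpha,g_\alpha$. We choose the signs so that $g_\alpha\ge0$. The number of modes with $g_\alpha>0$ is one less than the number of distinct values of $E$ (Lemma~\ref{l:modes}).

For a smooth function $f$ on $\T=\R/\Z$, put
\[
\cY^{N,\alpha}_t(f)=\frac1{\sqrt N}\sum_{x\in\T_N}f(\tfrac xN)\phi_\alpha(\eta_t(x)),\qquad m^N_\alpha=\cY^{N,\alpha}_t(1).
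\]
The masses $m^N_\alpha$ are conserved. Define the velocities and the moving fields by
\begin{equation}\label{e:V}
V_\alpha(m)=\eps Nv_\alpha-\lambda\Big(g_\alpha m_\alpha+\sum_\beta g_\beta m_\beta\Big),\qquad
\cZ^{N,\alpha}_t(f)=\cY^{N,\alpha}_t\Big(f\big(\cdot-V_\alpha(m^N)t\big)-\int_\T f\Big).
\end{equation}

\subsection{The stochastic Burgers equation and the periodic KPZ fixed point}

For $\theta\in\R$, let $\mathrm{SBE}(\theta)$ be the stationary energy solution on $\T$ of
\[
\partial_t\zeta=\Delta\zeta+\theta\nabla\zeta^2+\sqrt2\,\nabla\xi .
\]
Here $\xi$ is a space-time white noise and $\zeta_0$ is a white noise with its spatial average removed. The case $\theta=0$ is the OU process. Write $h_\zeta$ for the primitive of $\zeta$ with zero average. For $\theta\neq0$ the solution is given by the Cole--Hopf formula \cite{GP18}
\begin{equation}\label{e:CH}
\zeta_t=\theta^{-1}\nabla\log\int_\T e^{\theta h_{\zeta_0}(x)}Z_t(x,\cdot)\,\dd x,
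\end{equation}
where $Z$ is the Green function of $\partial_tZ=\Delta Z+\sqrt2\theta Z\xi$ on $\T$.

Let $\fL$ be the directed landscape of \cite{DOV}, and $\fL^{\rm per}$ the periodic directed landscape of \cite{ACS}. In both we multiply the time arguments by $2\sqrt2$ and divide the values by $\sqrt2$. Thus $\fL(x,0;y,t)$ fluctuates around $-(x-y)^2/4t$. The periodic KPZ fixed point is the Markov process
\[
\mathfrak h_t(y)=\max_{x\in\T}\{\mathfrak h_0(x)+\fL^{\rm per}(x,0;y,t)\}.
\]
It is the scaling limit of periodic TASEP \cite{BLL,ACS}, from which it inherits the invariance of the standard Brownian bridge modulo constants. We call it \emph{stationary} when $\mathfrak h_0$ is such a bridge, independent of $\fL^{\rm per}$.

\subsection{Main result}

\begin{thm}\label{t:comp}
Let $0<\gamma\le1/2$. Let $m$ be a standard Gaussian vector in $\R^d$ and let $\zeta^{N,\alpha}$ be $\mathrm{SBE}(\lambda g_\alpha)$, all independent. Fix $T>0$, modes $\alpha_1,\dots,\alpha_n$, smooth real functions $f_1,\dots,f_n$ and a bounded continuous $\Phi:\R^{d+n}\to\R$. Then
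\[
\lim_{N\to\infty}\ \sup_{t_1,\dots,t_n\in[0,T]}\Big|\E\,\Phi\big(m^N,(\cZ^{N,\alpha_j}_{t_j}(f_j))_{j\le n}\big)-\E\,\Phi\big(m,(\zeta^{N,\alpha_j}_{t_j}(f_j))_{j\le n}\big)\Big|=0 .
\]
\end{thm}

\begin{thm}\label{t:main}
Let $0<\gamma<1/2$. The following limits hold jointly, in the sense of finite-dimensional distributions.
\begin{itemize}
\item[(i)] If $g_\alpha>0$, then $(\cZ^{N,\alpha}_{t/\lambda})_{t\ge0}$ converges to $(\nabla\mathfrak h^\alpha_{g_\alpha t})_{t\ge0}$, where $\mathfrak h^\alpha$ is a stationary periodic KPZ fixed point.
\item[(ii)] If $g_\alpha=0$, then $(\cZ^{N,\alpha}_t)_{t\ge0}$ converges to the OU process $\mathrm{SBE}(0)$.
\item[(iii)] The vector $m^N$ converges to a standard Gaussian vector $m$.
\end{itemize}
The $d$ limiting processes and $m$ are independent.
\end{thm}

\begin{rem}
Time $t/\lambda$ is microscopic time $tN^{3/2+\gamma}$. For the ABC model, Theorem~\ref{t:main} gives two independent fixed points when $E_A,E_B,E_C$ are distinct, which is Case (III) of \cite{CGMO}. It gives one fixed point and one OU process when exactly two of them agree, as in Cases (I) and (II).
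\end{rem}

\begin{rem}
One may use the deterministic velocity $\eps Nv_\alpha$ in (i). The limit is then translated at the finite random velocity $-g_\alpha m_\alpha-\sum_\beta g_\beta m_\beta$. This is the transport by the masses found in \cite{CGMO} for $\gamma=1/2$. In (ii) the corresponding velocity is of order $\lambda$, so the random frame is needed.
\end{rem}

\section{Associated generators}\label{s:gen}

\subsection{Fock space and the Burgers generator}

Let $\cF$ be the complex $L^2$ space of an $\R^d$-valued white noise on $\T$, viewed as a symmetric Fock space. The component of degree $n$ of $u\in\cF$ is a symmetric kernel in $n$ momenta $\bk\in\Z^n$ and $n$ mode labels. We normalise the kernels so that $\|u\|$ is their $\ell^2$ norm. We write $u_{\le n}$ and $u_{\ge n}$ for truncations in degree. A \emph{polynomial} is an element with finitely many nonzero coefficients.

Let $\iota=\sqrt{-1}$ and $e_k(x)=e^{2\pi\iota kx}$. The operator $a^*_{k\alpha}$ creates $e_k$ in mode $\alpha$, and $a_{k\alpha}$ is its adjoint. The noise tested against $e_k$ acts as $a^*_{k\alpha}+a_{-k,\alpha}$. In particular its mass is $m_\alpha=a^*_{0\alpha}+a_{0\alpha}$. Let $\cN$ be the degree and $\cS$ multiplication by $-|2\pi\bk|^2$. Put
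\[
\|u\|_r=\|(1-\cS)^{r/2}u\|,\qquad \la\bk\ra=(1+|\bk|^2)^{1/2}.
\]

Let $\cH$ be the $L^2$ space of one white noise with zero average, and $\cH_0$ its subspace of centred functions. The elements of $\cF$ which do not depend on $m$ form $\cH^{\otimes d}$. For $p\in\Z^d$, let $\cH^{(p)}\subset\cH^{\otimes d}$ be the subspace on which the momenta of each mode $\alpha$ add up to $p_\alpha$.

On $\cH$ put $\mathcal G_+=-2\pi\iota\sum_{q,l\ne0}(q+l)a_q^*a_l^*a_{q+l}$ and $JG(\zeta)=G(-\zeta)$. We use the following facts from \cite{GP18,GP20}. The semigroup $P^\theta_t$ of $\mathrm{SBE}(\theta)$ is a strongly continuous contraction semigroup on $\cH$ which commutes with translations. For $G\in\cH$,
\begin{gather}
2\int_0^\infty\|(-\cS)^{1/2}P_t^\theta G\|^2\,\dd t\le\|G\|^2,\qquad (P^\theta_t)^*=P_t^{-\theta}=JP^\theta_tJ,\label{e:energy}\\
\partial_tP^\theta_tG=\big(\cS+\theta(\mathcal G_+-\mathcal G_+^*)\big)P^\theta_tG.\label{e:back}
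\end{gather}
Equation \eqref{e:back} is understood in integrated form against polynomials. It extends from the dense domain of \cite{GP20} to all $G$ by \eqref{e:energy} and Lemma~\ref{l:vertex} below. Set $\mathbf P_t^N=\bigotimes_\alpha P_t^{\lambda g_\alpha}$.

The continuum counterpart of $L_N$ is $\cL=\cS+\cA_0+\cA$, where $\cA=\cA_+-\cA_+^*$ and
\begin{equation}\label{e:A}
\cA_0=2\pi\iota\,\eps N\sum_{\alpha,k}v_\alpha k\,a^*_{k\alpha}a_{k\alpha},\qquad
\cA_+=-2\pi\iota\lambda\sum_{\alpha,\beta}g_\beta\sum_{q,l\in\Z}(q+l)\,a^*_{q\alpha}a^*_{l\beta}a_{q+l,\alpha}.
\end{equation}

\subsection{The particle generator}

Let $\cF_N\subset\cF$ be the subspace with all momenta in $(-N/2,N/2]$. By the unitary discrete Fourier transform, its kernels are functions of positions $\bx\in\T_N^n$. Let $b^*_{x\alpha}$ and $b_{x\alpha}$ be the creation and annihilation operators at site $x$.

Call $\bx$ \emph{simple} if its coordinates are distinct. For simple $\bx$ we identify $\prod_i\phi_{\alpha_i}(\eta(x_i))$ with $\prod_ib^*_{x_i\alpha_i}1$. This embeds $L^2(\nu)$ isometrically in $\cF_N$, as the kernels supported on simple points. Let $R$ be the orthogonal projection of $\cF$ onto $L^2(\nu)$. On kernels, $\nabla_xf(\bx)=f(\sigma_x\bx)-f(\bx)$, where $\sigma_x$ applies the transposition $(x,x+1)$ to every coordinate.

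We have $L_N=N^2\sum_x\nabla_x+\eps N^2A$ with $A=\frac12\sum_x(E_{\eta(x)}-E_{\eta(x+1)})\nabla_x$. The operator $A$ is antisymmetric, because its coefficients sum to zero and each changes sign under its own exchange. Hence
\[
-\mathrm{Re}\la f,L_Nf\ra=D_N(f):=\frac{N^2}2\sum_x\|\nabla_xf\|^2 .
\]
Put $\|f\|_{1,N}^2=\|f\|^2+D_N(f)$.

By \eqref{e:modes}, $A=A_0+A_+-A_+^*$, where $A_0$ preserves the degree and $A_+$ raises it by one. Explicitly,
\begin{gather}
A_0f(\bx)=\frac12\sum_iv_{\alpha_i}\big[f(\sigma_{x_i}\bx)-f(\sigma_{x_i-1}\bx)\big],\label{e:A0}\\
A_+R=R\mathsf A_+\ \text{ on }\cF_N,\qquad
\mathsf A_+=-\frac12\sum_{x,\alpha,\beta}g_\beta\big(b^*_{x\alpha}b^*_{x+1,\beta}+b^*_{x\beta}b^*_{x+1,\alpha}\big)(b_{x+1,\alpha}-b_{x\alpha}).\label{e:Aplus}
\end{gather}
To check \eqref{e:Aplus}, note that at a simple point only bonds containing exactly one coordinate contribute to either side. On such a bond the identity follows from $E=\sum g_\beta\phi_\beta$. Moreover, $\mathsf A_+$ maps non-simple points to non-simple points.

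\subsection{Cutoffs and two elementary bounds}

For a small $\kappa\in(0,\gamma/4)$ put
\[
M=\lceil N^\kappa\rceil,\qquad K=N\eps^{3/2},\qquad \tau=(\eps N)^{-1/2}=\eps^{1/2}/\lambda .
\]
Let $\Pi$ be the projection onto degrees at most $M$ and momenta in $[-K,K]$.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$ and of $t\in[0,T]$. We write $a\prec b$ if $a\lesssim M^cb$, where $c$ depends only on $d$, and in particular \emph{not on $\kappa$}. Thus $\log N\prec1$ and $\lambda^{3\kappa}\prec1$. Only finitely many exponents $c$ occur. We fix $\kappa$ so small that every quantity shown below to be $\prec\eps^{1/4}$ tends to zero.

The first bound is a variant of the estimates in \cite[Section 2]{GP20}.

\begin{lem}\label{l:vertex}
Let $\cV=\sum_{q,l}c(q,l)a^*_{q\alpha}a^*_{l\beta}a_{q+l,\alpha}$ and $r,s\ge0$. Then
\begin{equation}\label{e:vertex}
|\la F,\cV u\ra|\le\Big(\sup_k\la k\ra^{-2r}\sum_{q+l=k}\frac{|c(q,l)|^2}{\la(q,l)\ra^{2s}}\Big)^{1/2}\|\cN F\|_s\,\|\cN^{1/2}u\|_r .
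\end{equation}
Suppose that $|c(q,l)|\lesssim\lambda|q+l|$ and that $F$ has degree at most $M+1$. Then
\begin{equation}\label{e:v1}
|\la F,\cV u\ra|+|\la F,\cV^*u\ra|\prec\lambda\|F\|_1\|u\|_{1/2+\kappa}.
\end{equation}
If moreover $c(q,l)=0$ whenever $|q|,|l|,|q+l|\le K$, then
\begin{equation}\label{e:v2}
|\la F,\cV u\ra|+|\la F,\cV^*u\ra|\prec\eps^{1/4}\|F\|_1\|u\|_1 .
\end{equation}
\end{lem}

\begin{proof}
Bound the form by $\sum|c(q,l)|\,\|a_{q\alpha}a_{l\beta}F\|\,\|a_{q+l,\alpha}u\|$. Cauchy--Schwarz, first at fixed $k=q+l$ and then in $k$, gives \eqref{e:vertex}. For \eqref{e:v1} take $(s,r)=(1,\frac12)$, and then $(\frac12+\kappa,1)$ with $F$ and $u$ interchanged. For \eqref{e:v2} take $s=r=1$ and use $\lambda K^{-1/2}=\eps^{1/4}$.
\end{proof}

The second bound is a trace inequality. For a function $u$ on $\Z^n$, $n\ge2$,
\begin{equation}\label{e:trace}
\sum_{\bp\in\Z^{n-1}}\la\bp\ra\Big(\sum_q|u(q,p_1-q,p_2,\dots,p_{n-1})|\Big)^2\lesssim\sum_{\bk}\la\bk\ra^2|u(\bk)|^2 .
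\end{equation}
It follows from Cauchy--Schwarz and $\sum_q\la(q,p_1-q,p_2,\dots)\ra^{-2}\lesssim\la\bp\ra^{-1}$. Both \eqref{e:vertex} and \eqref{e:trace} remain valid when momenta are added modulo $N$.

\section{Proof of Theorems~\ref{t:comp} and~\ref{t:main}}\label{s:proof}

For $p\in\Z^d$ let $\Omega=2\pi\sum_\alpha p_\alpha V_\alpha(m)$, a multiplication operator on $\cF$. Let $\Omega^N$ be the same expression with $m^N$ in place of $m$. It commutes with $L_N$. The proof rests on the next two propositions.

\begin{prop}\label{p:approx}
For every $G$ in a set with dense linear span in $\cH^{(p)}$, the following hold.
\begin{itemize}
\item[(a)] Every sequence $\mathbf P^N_{t_N}G$ with $t_N\in[0,T]$ is relatively compact.
\item[(b)] There are $C^1$ curves $w_t=\Pi w_t$ and functions $\cE_t$, depending on $N$, such that
\begin{gather*}
\sup_{t\le T}\|w_t-\mathbf P^N_tG\|\to0,\qquad \int_0^T\cE_t^2\,\dd t\lesssim1,\\
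\|w_t\|_1+\tau\|\partial_tw_t\|\prec\cE_t,\qquad \|(\cL-\iota\Omega-\partial_t)w_t\|_{-1}\prec\eps^{1/4}\cE_t .
\end{gather*}
\end{itemize}
\end{prop}

\begin{prop}\label{p:excl}
For each $f\in L^2(\nu)$ there is $\tilde f\in\cF_N$ with $\|\tilde f\|_1\prec\|f\|_{1,N}$ such that, for all $w=\Pi w$,
\begin{align}
|\la f,Rw\ra-\la\tilde f,w\ra|&\prec N^{-1/2}\|f\|_{1,N}\|w\|,\label{e:ex1}\\
|\la f,(L_N-\iota\Omega^N)Rw\ra-\la\tilde f,(\cL-\iota\Omega)w\ra|&\prec\eps^{3/4}\|f\|_{1,N}\|w\|_1 .\label{e:ex2}
\end{align}
The constants do not depend on $f$ or $w$.
\end{prop}

\subsection{Comparison of the semigroups}

\begin{lem}\label{l:semi}
For every $G\in\cH^{(p)}$ we have $\sup_{t\le T}\|e^{t(L_N-\iota\Omega^N)}RG-R\mathbf P^N_tG\|\to0$.
\end{lem}

\begin{proof}
All the operators are contractions, so we may take $G$ as in Proposition~\ref{p:approx}. Let $r_t=(L_N-\iota\Omega^N-\partial_t)Rw_t$. Apply \eqref{e:ex1} to $\partial_tw_t$ and \eqref{e:ex2} to $w_t$. Since $N^{-1/2}\tau^{-1}=\eps^{1/2}$, we obtain
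\[
|\la f,r_t\ra|\le\delta_N\cE_t\|f\|_{1,N}\quad\text{for all }f,\qquad\text{with }\delta_N\prec\eps^{1/4}.
\]
The difference $y_t=e^{t(L_N-\iota\Omega^N)}Rw_0-Rw_t$ solves $\partial_ty_t=(L_N-\iota\Omega^N)y_t+r_t$ with $y_0=0$. Therefore
\[
\partial_t\|y_t\|^2\le-2D_N(y_t)+2\delta_N\cE_t\|y_t\|_{1,N}\le\|y_t\|^2+\delta_N^2\cE_t^2 .
\]
Gronwall's lemma gives $\sup_{t\le T}\|y_t\|\lesssim\delta_N\to0$.
\end{proof}

\subsection{Finite-dimensional distributions}

Let $\mathcal C$ be the algebra of bounded continuous functions of finitely many nonzero Fourier modes of the $d$ fields. We claim that
\begin{equation}\label{e:clt}
\|G(\cY^N)-RG\|_{L^2(\nu)}\to0\qquad\text{for }G\in\mathcal C.
\end{equation}
First let $G=\exp(\iota\sum_\alpha\zeta^\alpha(f_\alpha))$, where the $f_\alpha$ are real trigonometric polynomials with zero average. Put $s^2=\sum_\alpha\|f_\alpha\|_{L^2}^2$ and $y_x=N^{-1/2}\sum_\alpha f_\alpha(x/N)\phi_\alpha(\eta(x))$. For large $N$,
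\[
G(\cY^N)=\prod_xe^{\iota y_x},\qquad RG=e^{-s^2/2}\prod_x(1+\iota y_x).
\]
By independence and Taylor's formula, both norms and the inner product tend to $1$. This proves \eqref{e:clt} for exponentials. A general $G$ is approximated in $\cF$ by linear combinations $G'$ of exponentials. The central limit theorem gives $\|(G-G')(\cY^N)\|\to\|G-G'\|$, and \eqref{e:clt} follows.

Let $\mathcal C^{(p)}=\mathcal C\cap\cH^{(p)}$. Averaging over translations shows that it is dense in $\cH^{(p)}$. For $G\in\mathcal C^{(p)}$ we have $G(\cZ^N_t)=e^{-\iota t\Omega^N}G(\cY^N_t)$. Hence
\begin{equation}\label{e:markov}
\E\big[G(\cZ^N_{s+t})\,\big|\,\eta_r,\ r\le s\big]=e^{-\iota s\Omega^N}\big(e^{t(L_N-\iota\Omega^N)}G(\cY^N)\big)(\eta_s).
\end{equation}

Let $H$ be bounded and continuous, and let each $G_j$ belong to some $\mathcal C^{(p)}$. Let $0=t_0\le\dots\le t_n\le T$ depend on $N$. We show by induction on $n$ that
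\begin{equation}\label{e:fdd}
\E\Big[H(m^N)\prod_{j=0}^nG_j(\cZ^N_{t_j})\Big]-\E\Big[H(m)\prod_{j=0}^nG_j(\zeta^N_{t_j})\Big]\to0 .
\end{equation}
The case $n=0$ is the central limit theorem. For the inductive step, note that Proposition~\ref{p:approx}(a) extends by density to all of $\cH^{(p)}$. After passing to a subsequence, $\mathbf P^N_{t_n-t_{n-1}}G_n$ converges. Given $\delta>0$, choose $G'\in\mathcal C^{(p)}$ within $\delta$ of the limit, where $p$ is the momentum of $G_n$.

By \eqref{e:clt}, \eqref{e:markov}, Lemma~\ref{l:semi} and stationarity, we may replace $G_n$ at time $t_n$ by $G'$ at time $t_{n-1}$ in both expectations. The error is $O(\delta)+o(1)$. The product $G_{n-1}G'$ again has a definite momentum, so \eqref{e:fdd} follows.

The Fourier coefficients of both processes are tight, uniformly in time. The products in \eqref{e:fdd} span a self-adjoint algebra of bounded continuous functions which separates points. The two joint laws therefore have the same limit along any subsequence on which both converge. This proves Theorem~\ref{t:comp} for trigonometric polynomials $f_j$. Smooth $f_j$ follow from $\E|\cZ^{N,\alpha}_t(f)|\le\sum_k|\hat f(k)|$ and the same bound for $\zeta^{N,\alpha}$.

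Theorem~\ref{t:main} follows from Theorem~\ref{t:comp}, which is uniform in the times, and Theorem~\ref{t:SBE}. \qed

\section{An operator commuting with the Burgers semigroup}\label{s:Q}

Let $\zeta,\zeta'$ be independent white noises with zero average, and $h=h_\zeta+h_{\zeta'}$. Define
\[
X_\theta(\zeta,\zeta')=\frac1\theta\log\int_\T e^{\theta h}\quad(0<\theta<\infty),\qquad X_\infty(\zeta,\zeta')=\max h .
\]
Let $\cK_\theta G(\zeta)=\E[X_\theta(\zeta,\zeta')G(\zeta')\mid\zeta]$. Let $\cK^0_\theta$ be the compression of $\cK_\theta$ to $\cH_0$, and put
\[
Q_\theta=\cK^0_\theta J:\cH_0\to\cH_0 .
\]

\subsection{Commutation and smoothing}

\begin{prop}\label{p:Q}
\begin{itemize}
\item[(i)] For $0<\theta\le\infty$, the operator $Q_\theta$ is compact, commutes with translations and has dense range. Moreover $Q_\theta\to Q_\infty$ in norm as $\theta\to\infty$.
\item[(ii)] For $0<\theta<\infty$ we have $P^\theta_tQ_\theta=Q_\theta P_t^\theta$.
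\item[(iii)] For $s\in\R$ and $0<r\le1/2$, with constants independent of $\theta\in(0,\infty)$,
\begin{align}
\|(1+\cN)^{s+1/2}\cK_\theta G\|&\le C_s\|(1+\cN)^sG\|,\label{e:Q1}\\
\|(1+\cN)^s\cK_\theta G\|_{1/2+r}&\le C_{s,r}(1+\theta)^{3r}\|(1+\cN)^sG\|.\label{e:Q2}
\end{align}
Since $J=(-1)^{\cN}$, the same bounds hold for $Q_\theta$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The kernels are symmetric and translation invariant, and $0\le X_\theta\uparrow X_\infty\in L^2$. It remains to show that $\cK_\theta^0$ is injective. Suppose $\cK^0_\theta G=0$. The Brownian bridge has full support modulo constants and $G$ is centred. By continuity,
\[
\E\Big[G(\zeta')\,\theta^{-1}\log\int e^{\theta(\varphi+h_{\zeta'})}\Big]
\]
is independent of $\varphi\in C(\T)$, with the maximum replacing the logarithm if $\theta=\infty$.

For $\theta<\infty$, take $e^{\theta\varphi}=1+s\psi$ and expand in $s$. Then $G$ is orthogonal to all powers of the bounded variable $\int\psi e^{\theta h_{\zeta'}}/\int e^{\theta h_{\zeta'}}$, and so to its complex exponentials. These variables are linear in $\psi$ and determine $\zeta'$. Hence $G=0$.

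For $\theta=\infty$, let $\varphi$ have increasingly narrow peaks of heights $c_0,\dots,c_n$ at distinct points $x_0,\dots,x_n$. Then $\E[G\max_i(c_i+h_{\zeta'}(x_i))]$ does not depend on the $c_i$. Its derivative in $c_0$ is the integral of $G$ over the event $\{h_{\zeta'}(x_i)-h_{\zeta'}(x_0)<c_0-c_i\text{ for all }i\ge1\}$. All these integrals vanish, so again $G=0$.

(ii) Let $\varphi_*(x)=\cos2\pi x$. For $\varphi,\varphi'\in C(\T)$ set
\begin{equation}\label{e:free}
\begin{aligned}
\sF^\theta_t(\varphi,\varphi')&=\frac1\theta\log\iint_{\T^2} e^{\theta\varphi(x)}Z_t(x,y)e^{\theta\varphi'(y)}\,\dd x\,\dd y,\\
\Gamma^\theta_t(\varphi,\varphi')&=\E\big[\sF^\theta_t(\varphi,\varphi')-\sF^\theta_t(\varphi_*,\varphi_*)\big].
\end{aligned}
\end{equation}
The difference inside the expectation is bounded by $\|\varphi\|_\infty+\|\varphi'\|_\infty+2$. Reversing the noise in time shows that $Z_t$ and its transpose have the same law. Thus $\Gamma^\theta_t$ is symmetric.

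By \eqref{e:CH}, the quantity $X_\theta(\zeta_t,\zeta')-\sF^\theta_t(h_{\zeta_0},h_{\zeta'})$ does not depend on $\zeta'$. For real $G,G'\in\cH_0$ it follows that
\begin{equation}\label{e:kernel}
\la G,P^\theta_t\cK^0_\theta G'\ra=\E\big[G(\zeta)G'(\zeta')\Gamma_t^\theta(h_\zeta,h_{\zeta'})\big].
\end{equation}
So $P_t^\theta\cK^0_\theta$ is self-adjoint. By \eqref{e:energy} it equals $\cK_\theta^0JP_t^\theta J$. Multiply on the right by $J$.

(iii) The kernel $X=X_\theta$ is a function of the single white noise $(\zeta+\zeta')/\sqrt2$. Its component of total degree $j$ therefore splits into parts of bidegree $(n,j-n)$, whose squared norms have the binomial proportions $2^{-j}\binom jn$. This also holds for the weighted norms, when they count the momenta of both variables. Under the binomial law, $\E(1+n)^s\le C_s(1+j)^s$ for every real $s$. Bounding operator norms by Hilbert--Schmidt norms, we are reduced to
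\begin{equation}\label{e:Xb}
\|(1+\cN)^{1/2}X\|\le C,\qquad\|X\|_{1/2+r}\le C_r(1+\theta)^{3r}.
\end{equation}
Let $\mu=e^{\theta h}/\int e^{\theta h}$ and $\mu_k=\int e_{-k}\mu$. Since $a_k$ is the derivative in the direction $e_{-k}$,
\begin{equation}\label{e:der}
a_kX=\frac{\iota\mu_k}{2\pi k},\qquad a_ja_kX=-\frac{\theta(\mu_{j+k}-\mu_j\mu_k)}{4\pi^2jk}.
\end{equation}
The derivatives in $\zeta'$ are the same. As $|\mu_k|\le1$, the first bound in \eqref{e:Xb} follows.

Let $[h]$ be the $\frac13$-H\"older seminorm of $h$. Integrating $\mu$ near its maximum gives $\sup\mu\le e(1+\theta^3[h]^3)$. Hence $\sum_k\E|\mu_k|^2\le CB$ with $B=(1+\theta)^3$. Splitting the next sum at $|k|=B$ yields
\[
\|X\|^2_{1/2+r}\le C+C\sum_{k\ne0}|k|^{2r-1}\E|\mu_k|^2\le C_rB^{2r}.\qedhere
\]
\end{proof}

For the rest of this section, fix a mode with $g_\alpha>0$ and put $\theta=\lambda g_\alpha$. We drop $\theta$ from the notation. Let $Q_*$ be the limit of $Q$ as $N\to\infty$. It is $Q_\infty$ if $\gamma<1/2$ and $Q_{g_\alpha}$ if $\gamma=1/2$.

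\begin{lem}\label{l:cont}
For every $G\in\cH$ we have $\sup_{s\le\tau}\|P_sG-G\|\to0$ as $N\to\infty$.
\end{lem}

\begin{proof}
By density we may take $G=Q_*G'$. Let $f$ be a polynomial. Since $P_sQG'=QP_sG'$, the bounds \eqref{e:vertex} and \eqref{e:Q2} applied to \eqref{e:back} give $|\partial_s\la f,P_sQG'\ra|\le C_f\lambda^{1+3\kappa}\|G'\|$. Now $\tau\lambda^{1+3\kappa}=\eps^{1/2}\lambda^{3\kappa}\to0$. So $\sup_{s\le\tau}|\la f,P_sG-G\ra|\to0$ for polynomials $f$, and hence for all $f\in\cH$. Take $f=G$ and use $\|P_sG-G\|^2\le2\,\mathrm{Re}\la G,G-P_sG\ra$.
\end{proof}

\subsection{Deformations of the circle}

For $l\ne0$ define on $\cH$
\[
T_l=\sum_{k\ne0,l}k\,a^*_{k-l}a_k,\qquad U_l=\sum_{k\ne0,l}a^*_{k-l}a_k,\qquad C_l=\sum_{k\ne0,l}a_{l-k}a_k .
\]
The operator $T_l$ comes from the vector field $e_{-l}\partial_x$. In general it costs a full derivative:
\begin{equation}\label{e:Ttriv}
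\|(1+\cN)^{-1/2}T_lG\|\le\|G\|_1 .
\end{equation}
On the range of $Q$ we gain half a derivative, thanks to the following identity.

\begin{lem}\label{l:ward}
For every centred polynomial $G$ we have, in each positive degree,
\begin{equation}\label{e:ward}
T_l\cK G=\cK T_lG-l\,\cK U_lG-l\,C_l\cK G+2\pi\iota\,\theta^{-1}l^2a_l\cK G .
\end{equation}
\end{lem}

\begin{proof}
Let $T_l'$ be $T_l$ acting on $\zeta'$. Put $z_j=(\zeta+\zeta')(e_j)$ and $\varsigma_j=\sin(2\pi j\delta)/(2\pi j\delta)$. When tested against polynomials, $(T_l+T_l')X$ is the limit as $\delta\to0$ of
\[
\sum_{k\ne0,l}\varsigma_{k-l}\,z_{k-l}\,k\,a_kX-2\sum_{k\neq0,l}\varsigma_{k-l}\,k\,a_{l-k}a_kX .
\]
Symmetrise the second term under $k\mapsto l-k$. Its coefficient becomes $k\varsigma_{k-l}+(l-k)\varsigma_k$. This tends to $l$, and it is bounded by $3|l|$ because $j\mapsto j\varsigma_j$ is $1$-Lipschitz. By \eqref{e:der} and dominated convergence, the second term tends to $-lC_lX$.

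By \eqref{e:der}, the first sum equals $\frac\iota{2\pi}(I_\delta-\varsigma_lz_{-l})$, where
\[
I_\delta=\int e_{-l}(x)\mu(x)\frac{h(x+\delta)-h(x-\delta)}{2\delta}\,\dd x
=\int\frac{(e_{-l}\mu)(x)+(e_{-l}\mu)(x+\delta)}{2\delta}\,\Delta_\delta h(x)\,\dd x
\]
and $\Delta_\delta h(x)=h(x+\delta)-h(x)$. The trapezoid rule for the exponential gives
\[
\tfrac12\big(\mu(x)+\mu(x+\delta)\big)\,\theta\Delta_\delta h(x)=\Delta_\delta\mu(x)+O\big(\|\mu\|_\infty|\theta\Delta_\delta h(x)|^3\big).
\]
The $\frac25$-H\"older norm of $h$ and $\|\mu\|_\infty$ have all moments. Hence, in $L^2$,
\[
I_\delta\to-\theta^{-1}\int e_{-l}'\,\mu=2\pi\iota l\,\theta^{-1}\mu_l.
\]
We conclude that
\[
(T_l+T'_l)X=-lC_lX+2\pi\iota\,\theta^{-1}l^2a_lX-\tfrac\iota{2\pi}z_{-l}.
\]
Test this against $f(\zeta)G(\zeta')$, with $f$ a centred polynomial. The last term drops out. The transpose of $T_l$ for the bilinear pairing $\E[GG']$ is $\sum_kk\,a^*_{-k}a_{l-k}=lU_l-T_l$. This gives \eqref{e:ward}.
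\end{proof}

\begin{prop}\label{p:half}
Let $G\in\cH_0$ with $\|G\|_1<\infty$, and let $u=QG$. Then
\[
\sum_{0<|l|\le K}l^{-2}\|T_lu_{\le M+1}\|^2_{1/2}\prec\eps^{-1/2}\|u\|_1^2+\|G\|_1^2 .
\]
\end{prop}

\begin{proof}
By \eqref{e:Q2} with $r=1/2$ and Fatou's lemma, it suffices to treat polynomials. Since $J$ preserves all the norms, we may take $u=\cK^0G$. We bound the four terms of \eqref{e:ward}, each truncated at degree $M+1$.

For the first, \eqref{e:Q2} with $s=-1/2$, $r=\kappa$ and \eqref{e:Ttriv} give $\|(\cK T_lG)_{\le M+1}\|_{1/2}\prec\|G\|_1$. The weights $l^{-2}$ are summable.

For the second, Gaussian integration by parts gives $\cK a_k^*=a_{-k}\cK$. Thus $\cK U_lG=\sum_{k\ne0,l}a_{l-k}\cK a_kG$. By Minkowski's inequality and \eqref{e:Q2},
\[
\Big(\sum_l\|(\cK U_lG)_{\le M+1}\|_{1/2}^2\Big)^{1/2}\prec\sum_{k\ne0}\|\cK a_kG\|_{1/2}\prec\sum_{k\ne0}\|a_kG\|\lesssim\|G\|_1 .
\]

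The third contributes $\prec\|u\|_1^2$, by \eqref{e:trace}. The fourth contributes at most a constant times
\[
\theta^{-2}K\sum_l|l|\,\|a_lu_{\le M+2}\|^2_{1/2}\prec K\lambda^{-2}\|u\|_1^2=\eps^{-1/2}\|u\|_1^2.\qedhere
\]
\end{proof}

\section{Crossed fields}\label{s:cross}

In this section we prove Proposition~\ref{p:approx}.

\subsection{Regular solutions of the decoupled equation}

Let $j=\lceil8/\kappa\rceil$. Consider products $G=\bigotimes_\alpha G^\alpha$, where $G^\alpha$ has momentum $p_\alpha$ and is of one of two types.
\begin{itemize}
\item[(I)] Either $G^\alpha=1$, or $g_\alpha=0$ and $G^\alpha$ is a polynomial. We put $u^\alpha_t=e^{t\cS}G^\alpha$.
\item[(II)] $g_\alpha>0$ and $G^\alpha=Q_*^jH^\alpha$, with $H^\alpha\in\cH_0$ of momentum $p_\alpha$. We put
\[
\bar u^\alpha_t=\frac1\tau\int_0^\tau P_{t+s}Q^{j-1}H^\alpha\,\dd s,\qquad u^\alpha_t=Q\bar u_t^\alpha .
\]
\end{itemize}
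By Proposition~\ref{p:Q}(i), these products span a dense subspace of $\cH^{(p)}$. In type (II), $P_tG^\alpha-Q_*^jP_tH^\alpha\to0$ uniformly in $t$, and $Q_*$ is compact. This proves part (a).

Let $u_t=\bigotimes_\alpha u_t^\alpha=\mathbf P^N_tu_0$. Lemma~\ref{l:cont} gives $u_0\to G$. Define
\[
\cE_t=1+\sum_{\alpha\text{ of type (II)}}\big(\|u^\alpha_t\|_1+\|\bar u^\alpha_t\|_1+\tau\|\partial_tu_t^\alpha\|_1\big).
\]
Since $\tau\partial_tu^\alpha_t=(P_{t+\tau}-P_t)Q^jH^\alpha$, the energy inequality \eqref{e:energy} gives $\int_0^T\cE_t^2\,\dd t\lesssim1$. Moreover,
\begin{equation}\label{e:reg}
\|u_t\|_1+\tau\|\partial_tu_t\|_1\lesssim\cE_t,\quad\ \|u_t\|_1\lesssim\tau^{-1/2},\quad\ \|u^\alpha_t\|_{1/2}\prec1,\quad\ \|(u_t)_{\ge M}\|\lesssim N^{-4}.
\end{equation}
The second bound follows from \eqref{e:energy} and the time average, and the third from \eqref{e:Q2}. For the last, apply \eqref{e:Q1} $j$ times to get $\|(1+\cN)^{j/2}u_t\|\lesssim1$, and note that $M^{j/2}\ge N^4$.

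\subsection{The corrector}

We sort the terms of $\cA_+$ in \eqref{e:A}, each taken together with minus its adjoint.
\begin{itemize}
\item The terms with $\alpha=\beta$ and $q,l\ne0$ are the nonlinearities in \eqref{e:back}.
\item The terms with $l=0$, or with $\alpha=\beta$ and $q=0$, act on $\cH^{(p)}$ as $\iota\Omega_1$. Here $\Omega=\Omega_0+\Omega_1$, with $\Omega_0$ constant and $\Omega_1$ linear in $m$.
\item The remaining terms have $\alpha\ne\beta$ and $l\neq0$. Let $\cB$ be the sum of those with $|l|\le K$, and $\cB^>$ the sum of the others.
\end{itemize}
Also $\cA_0=\iota\Omega_0$ on $\cH^{(p)}$. Therefore, coefficient by coefficient,
\begin{equation}\label{e:defect}
(\cL-\iota\Omega-\partial_t)u_t=\cB u_t+\cB^>u_t .
\end{equation}
If $\alpha\ne\beta$ and $g_\beta\ne0$, then $v_\alpha\ne v_\beta$ by Lemma~\ref{l:modes}. We may thus define $\cW=\cW_+-\cW_+^*$ by
\[
\cW_+=\frac1{\sqrt N}\sum_{\alpha\ne\beta,\ g_\beta\ne0}\frac{g_\beta}{v_\beta-v_\alpha}\sum_{0<|l|\le K}\ \sum_q\frac{q+l}l\,a^*_{q\alpha}a^*_{l\beta}a_{q+l,\alpha}.
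\]
Commutation with $\cA_0$ multiplies each monomial by $2\pi\iota\eps Nl(v_\beta-v_\alpha)$. Consequently
\begin{equation}\label{e:hom}
[\cA_0,\cW]=-\cB,\qquad(\cA_0-\iota\Omega_0)\cW u_t=-\cB u_t .
\end{equation}

\begin{lem}\label{l:W}
For all $u\in\cH^{\otimes d}$ we have $\|\Pi\cW u\|\prec N^{-1/2}\|u\|_1$. For the solutions above,
\[
\|\Pi\cW u_t\|_{1/2}\prec N^{-1/2}\eps^{-1/4}\cE_t .
\]
\end{lem}

\begin{proof}
Only degrees up to $M+1$ of $u$ contribute, so we truncate each mode at that degree. The function $\sqrt N\cW u$ is a fixed linear combination, over $\alpha\ne\beta$, of
\[
\sum_l\frac1l\,a^*_{l\beta}T^\alpha_lu,\qquad\sum_l\frac1l\,a_{l\beta}T^\alpha_{-l}u,\qquad\sum_la^*_{0\alpha}a^*_{l\beta}a_{l\alpha}u,\qquad\sum_la_{l\beta}U^\alpha_{-l}u .
\]
Here $0<|l|\le K$, and the superscript indicates the mode acted upon. The third sum preserves all nonzero momenta. The fourth merges two momenta, so \eqref{e:trace} applies to it. Both have $\|\cdot\|_{1/2}$ norm $\prec\|u\|_1$. The first two have $\|\cdot\|$ norm $\prec\|u\|_1$, by \eqref{e:Ttriv} and $\log K\prec1$. This proves the first claim.

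For the second claim write $u_t=u^\alpha\otimes u'$ and $y_l=l^{-1}T_{\pm l}u^\alpha$. If $a_l^\#$ denotes either $a_{l\beta}$ or $a^*_{l\beta}$, then
\[
\Big\|\sum_ly_l\otimes a_l^\#u'\Big\|^2\le\|(1+\cN)^{1/2}u'\|^2\sum_l\|y_l\|^2 .
\]
We distribute the weight $\la\bk\ra$ among the momenta of $y_l$, those of $u'$, and $l$. This gives
\[
\Big\|\sum_ly_l\otimes a_l^\#u'\Big\|_{1/2}^2\prec\|u'\|^2_{1/2}\sum_l\big(\|y_l\|^2_{1/2}+|l|\,\|y_l\|^2\big).
\]
We have $\|u'\|_{1/2}\prec1$ by \eqref{e:reg}, and $\sum_l|l|\,\|y_l\|^2\prec\cE_t^2$ by \eqref{e:Ttriv}. It remains to see that $\sum_l\|y_l\|_{1/2}^2\prec\eps^{-1/2}\cE_t^2$. In type (II) this is Proposition~\ref{p:half}. In type (I) it follows from $\|T_lu^\alpha\|^2_{1/2}\lesssim|l|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:approx}(b)]
Let $c_t=\Pi\cW u_t$ and $w_t=\Pi u_t+c_t$. This is a $C^1$ curve, since it depends on finitely many coefficients of $u_t$. Lemma~\ref{l:W}, \eqref{e:reg} and the momentum cutoff give
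\begin{equation}\label{e:c}
\lambda\|c_t\|_{1/2+\kappa}\prec\eps^{3/4}\cE_t,\qquad
\|c_t\|_1\prec K^{1/2}\|c_t\|_{1/2}\prec\eps^{1/2}\cE_t,\qquad
\|\partial_tc_t\|\prec\eps^{1/2}\cE_t .
\end{equation}
The bounds on $\|w_t\|_1$ and $\|\partial_tw_t\|$ follow. Since $K\ge N^{1/4}$,
\[
\|w_t-u_t\|\prec N^{-4}+(K^{-1}+N^{-1/2})\tau^{-1/2}\lesssim\eps^{1/4}.
\]
Hence $w_t-\mathbf P^N_tG\to0$ uniformly in $t$.

The projection $\Pi$ commutes with $\cS$ and $\cA_0$. By \eqref{e:defect} and \eqref{e:hom},
\[
(\cL-\iota\Omega-\partial_t)w_t=[\cA-\iota\Omega_1,\Pi]u_t+\Pi\cB^>u_t+(\cS+\cA-\iota\Omega_1-\partial_t)c_t .
\]
We estimate each term in $\|\cdot\|_{-1}$. The last is $\prec\eps^{1/2}\cE_t$, by \eqref{e:v1} and \eqref{e:c}. The second is $\prec\eps^{1/4}\cE_t$, by \eqref{e:v2}.

In the first term, the momentum cutoff commutes with $\Omega_1$ and with every monomial of $\cA$ whose three momenta lie in $[-K,K]$. Its contribution is therefore $\prec\eps^{1/4}\cE_t$, again by \eqref{e:v2}. The commutator with the degree cutoff involves only the degrees $M$ and $M+1$ of $u_t$. By \eqref{e:v1}, interpolation and \eqref{e:reg}, it is
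\[
\prec\lambda\|(u_t)_{\ge M}\|_{3/4}\le\lambda\|(u_t)_{\ge M}\|^{1/4}\|u_t\|_1^{3/4}\lesssim\lambda N^{-1}\cE_t.\qedhere
\]
\end{proof}

\section{Removal of the exclusion rule}\label{s:excl}

In this section we prove Proposition~\ref{p:excl}. The form $D_N$ is diagonal in the degree, and only degrees $n\le M+1$ of $f$ matter. We discard the others. Mode labels are held fixed and omitted. For a kernel $F$ on $\T_N^n$ put $\partial_iF(\bx)=F(\bx+\mathbf e_i)-F(\bx)$. Then $\|F\|_1^2$ is comparable to $\|F\|^2+N^2\sum_i\|\partial_iF\|^2$.

\subsection{Extension to the diagonals}

\begin{lem}\label{l:ext}
There is $\tilde f\in\cF_N$, of degree at most $M+1$, with $R\tilde f=f$ and $\|\tilde f\|_1\prec\|f\|_{1,N}$.
\end{lem}

\begin{proof}
Fix the degree $n$. Let $r=5n^2$ and let $\mathbf z$ be uniform on $\{1,\dots,r\}^n$. We first show that, for $|\mathbf d|_\infty\le r+1$,
\begin{equation}\label{e:move}
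\sum_{\bx:\ \bx,\ \bx+\mathbf d\text{ simple}}|f(\bx+\mathbf d)-f(\bx)|^2\prec N^{-2}D_N(f).
\end{equation}
If $\mathbf d=s\mathbf e_i$, the move is the transposition of the sites $x_i$ and $x_i+s$. This is a product of $2|s|-1$ nearest-neighbour transpositions. The sum is then at most $4s^2\sum_y\|\nabla_yf\|^2$, for any $s$.

For general $\mathbf d$, the points $x_i+z_i$ are distinct and avoid all the points $x_j$ and $x_j+d_j$ with probability at least $1/2$. On this event, go from $\bx$ to $\bx+\mathbf z$ and then to $\bx+\mathbf d$, changing one coordinate at a time. All points of this path are simple. Apply Cauchy--Schwarz to its $2n$ steps, average over $\mathbf z$ and sum over $\bx$. The previous case bounds each step, which proves \eqref{e:move}.

Set $\tilde f=f$ at simple points, and $\tilde f(\bx)=\E[f(\bx+\mathbf z)\mid\bx+\mathbf z\text{ simple}]$ elsewhere. This preserves the symmetry of the kernels. The conditioning event has probability at least $1/2$, so $\|\tilde f\|\lesssim\|f\|$. By Jensen's inequality, $\|\partial_i\tilde f\|^2$ is bounded by a constant times averages of sums of the form \eqref{e:move}.
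\end{proof}

Call a pair of indices \emph{close} if the corresponding coordinates are within distance $3$. Let $\cD_1$ be the set of points with a close pair. Let $\cD_2$ be the set of points with two different close pairs, which may share an index. For kernels $F$ of degree at most $M+1$,
\begin{equation}\label{e:diag}
\|1_{\cD_1}F\|\prec N^{-1/2}\|F\|_1,\qquad\|1_{\cD_2}F\|\prec N^{-1}\|F\|_1 .
\end{equation}
If all momenta of $F$ lie in $[-K,K]$, then also
\begin{equation}\label{e:bern}
\|1_{\cD_1}F\|\prec(K/N)^{1/2}\|F\|=\eps^{3/4}\|F\| .
\end{equation}
Indeed, fix the close pairs. Given the other coordinates, one coordinate (two for $\cD_2$) is confined to a bounded number of values. Apply Fourier inversion and Cauchy--Schwarz in the confined coordinates. The three bounds then come from $\sum_k\la k\ra^{-2}\lesssim1$, from $\sum_{|k|,|l|\le N}\la(k,l)\ra^{-2}\lesssim\log N$, and from $\sum_{|k|\le K}1\lesssim K$.

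\subsection{Proof of Proposition~\ref{p:excl}}

Write $F=\tilde f$. The left side of \eqref{e:ex1} is $|\la(1-R)F,(1-R)w\ra|$, so \eqref{e:ex1} follows from \eqref{e:diag}. For \eqref{e:ex2} we compare the operators term by term. We say that a replacement \emph{costs} $\delta$ if its error is $\prec\delta\|F\|_1\|w\|_1$.

\medskip\noindent\emph{Step 1: the frame.}
Since $|\Omega_0|\lesssim\eps N$, the term $\Omega_0\la(1-R)F,(1-R)w\ra$ costs $\eps$ by \eqref{e:diag}. Multiplication by $m^N_\beta$ equals $Rm_\beta R$ plus a degree-preserving operator, of norm $O(nN^{-1/2})$ in degree $n$. Removing the two projections costs $N^{-1/2}$, by \eqref{e:diag}. The part of $\Omega$ linear in the masses thus costs $\lambda N^{-1/2}=\eps$.

\medskip\noindent\emph{Step 2: the symmetric part.}
We replace $\frac{N^2}2\sum_x\la\nabla_xf,\nabla_xRw\ra$ by $N^2\sum_i\la\partial_iF,\partial_iw\ra$. Both are sums over edges, and nearest-neighbour edges between simple points occur in both with the same weight. Every other edge either has a non-simple endpoint or exchanges two adjacent coordinates. An exchange is a path of two nearest-neighbour edges in $\cD_1$. The error is therefore $\prec\|F\|_1\,N\max_i\|1_{\cD_1}\partial_iw\|$. By \eqref{e:bern}, the cost is $\eps^{3/4}$.

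\medskip\noindent\emph{Step 3: creation and annihilation.}
By \eqref{e:Aplus},
\[
\la F,\mathsf A_+w\ra-\la RF,A_+Rw\ra=\la(1-R)F,\mathsf A_+w\ra .
\]
The function $\mathsf A_+w$ is supported on points having a pair at distance $1$. The function $(1-R)F$ is supported on points having a pair at distance $0$. Only $\cD_2$ contributes. As $\|\mathsf A_+w\|\prec N^{-1}\|w\|_1$, \eqref{e:diag} shows that the cost is $\eps$ after multiplication by $\eps N^2$. We did not use the momentum cutoff, so interchanging $F$ and $w$ handles $A_+^*$.

\medskip\noindent\emph{Step 4: transport.}
Let $\mathsf A_0F(\bx)=\frac12\sum_iv_{\alpha_i}[F(\bx+\mathbf e_i)-F(\bx-\mathbf e_i)]$ and $B=RA_0R-\mathsf A_0$. We claim that
\begin{equation}\label{e:B}
|\la F,Bw\ra|\prec N^{-2}\|F\|_1\|w\|_1,
\end{equation}
so that replacing $\eps N^2A_0$ by $\eps N^2\mathsf A_0$ costs $\eps$.

For $i<j$, define $B^{ij}$ as $B$, but with the exclusion rule imposed only on the pair $(i,j)$. That is, only the points with $x_i=x_j$ are removed, and only these two coordinates swap in \eqref{e:A0} when one moves onto the other. Each move is a bijection of the remaining points, with the opposite move as its inverse. Hence $B^{ij}$ is antisymmetric and annihilates constants. Its rows, and therefore its columns, vanish unless $|x_i-x_j|\le1$.

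A row of $B-\sum_{i<j}B^{ij}$ vanishes unless two different pairs are within distance $1$. This matrix is thus supported on $\cD_2\times\cD_2$, and its norm is $\prec1$. By \eqref{e:diag} it satisfies \eqref{e:B}.

It remains to treat one $B^{ij}$, say $B^{12}$. Use the coordinates $z=x_1-x_2$ and $\mathbf y=(x_2,\dots,x_n)$. The operator commutes with translations of $\mathbf y$. After a Fourier transform in $\mathbf y$, it becomes a family of matrices $B_{\bp}(z,z')$ with $|z|,|z'|\le1$. They satisfy $\|B_0\|\prec1$ and $\|B_{\bp}-B_0\|\prec|\bp|/N$.

The rows and columns of $B_0$ sum to zero. Its form therefore involves only differences in $z$, and is $\prec\|\partial_1F\|\,\|\partial_1w\|$. For the remainder, \eqref{e:trace} gives, for each $z$,
\[
\sum_{\bp}\la\bp\ra|\hat F(z,\bp)|^2\lesssim N^{-1}\|F\|_1^2,
\]
and likewise for $w$. Cauchy--Schwarz completes the proof of \eqref{e:B}.

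\medskip\noindent\emph{Step 5: from lattice to continuum symbols.}
The symbols $4N^2\sin^2(\pi k/N)$ and $(2\pi k)^2$ differ by $O(k^4/N^2)$. This costs $(K/N)^2$. The symbols $\eps N^2\sin(2\pi k/N)$ and $2\pi\eps Nk$ differ by $O(\eps k^2)$. This costs $\eps$.

Finally, let $k\equiv q+l$ modulo $N$. The coefficient of $g_\beta a^*_{q\alpha}a^*_{l\beta}a_{k\alpha}$ in $\eps N^2\mathsf A_+$ is
\[
-\iota\lambda N\Big(\sin\frac{2\pi q}N+\sin\frac{2\pi l}N\Big)=-2\pi\iota\lambda k\,1_{\{k=q+l\}}+O\Big(\lambda|k|\,\frac{|q|+|l|}N\Big).
\]
By \eqref{e:vertex} with $r=s=1$, the remainder and its adjoint cost $\lambda N^{-1/2}=\eps$. Adding the five steps gives \eqref{e:ex2}. \qed

\appendix

\section{Mode coupling theory}\label{a:mode}

\begin{lem}\label{l:modes}
If $g_\beta\ne0$, then $v_\alpha\ne v_\beta$ for all $\alpha\ne\beta$. The numbers $v_\beta$ with $g_\beta\ne0$ are exactly the roots of $\sum_{\mathsf a}\rho_{\mathsf a}/(E_{\mathsf a}-v)=0$. There is one root between any two consecutive distinct values of $E$, and no other.
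\end{lem}

\begin{proof}
If $(E-v_\beta)\phi_\beta=g_\beta\ne0$, then $E-v_\beta$ never vanishes. Every eigenfunction with eigenvalue $v_\beta$ is then a multiple of $1/(E-v_\beta)$. So the eigenvalue is simple, and the centring of $\phi_\beta$ is the stated equation. Conversely, each root gives such an eigenfunction. The left side of the equation increases from $-\infty$ to $\infty$ between consecutive poles, and does not vanish outside the extreme ones.
\end{proof}

Under the product measure with marginal $\rho\,(1+\sum_\beta y_\beta\phi_\beta)$, the mean current of $\phi_\alpha$ is
\[
\eps\,\mathrm{Cov}(E,\phi_\alpha)=\eps\Big(g_\alpha+v_\alpha y_\alpha-y_\alpha\sum_\beta g_\beta y_\beta\Big).
\]
Thus the $\phi_\alpha$ are the normal modes of NLFH, the self-coupling of mode $\alpha$ is $-\eps g_\alpha$, and its current contains no term $y_\beta^2$ with $\beta\ne\alpha$. NLFH predicts KPZ behaviour if $g_\alpha\ne0$ and diffusive behaviour otherwise, in agreement with Theorem~\ref{t:main}. For three species of equal density these are the modes of \cite{CGMO}, up to normalisation. The Euler equations for general $d$ are studied in \cite{SZ}.

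\section{The strong coupling limit of the periodic SBE}\label{a:fp}

\begin{thm}\label{t:SBE}
Let $\zeta^\theta$ be $\mathrm{SBE}(\theta)$ and let $\mathfrak h$ be the stationary periodic KPZ fixed point. As $\theta\to\infty$, $(\zeta^\theta_{t/\theta})_{t\ge0}$ converges to $(\nabla\mathfrak h_t)_{t\ge0}$ in finite-dimensional distributions.
\end{thm}

Such a limit is anticipated in \cite{ACS}. As in that paper, we compare with the line over short times. The commutation relation allows us to do so without gluing. We use the following results, stated in our normalisation.

\begin{itemize}
\item[(L1)] By \cite[Corollary 10.7]{DOV}, outside an event of probability $O(\delta^{10})$,
\[
\Big|\fL(x,s;y,t)+\frac{(x-y)^2}{4(t-s)}\Big|\le\delta^{3/10}(1+|x-y|)\qquad\text{for all }x\in\R,\ y\in[0,1],\ 0\le s<t\le\delta .
\]
\item[(L2)] Let $Z^\R$ be the analogue of $Z$ on the line. There are constants $c_\theta$ such that $\theta^{-1}\log Z^\R_{t/\theta}(x,y)+c_\theta t$ converges in law, locally uniformly, to $\fL(x,0;y,t)$. For bounded continuous $\varphi$, the function $\theta^{-1}\log\int e^{\theta\varphi(x)}Z^\R_{t/\theta}(x,y)\,\dd x+c_\theta t$ converges likewise to $\max_x\{\varphi(x)+\fL(x,0;y,t)\}$. See \cite{W}.
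\item[(L3)] In this scaling, the annealed point-to-point continuum polymer converges in law, in the uniform topology, to the geodesic of $\fL$ (\cite{DZ}, whose hypothesis is proved in \cite{W}). Quenched polymer measures are stochastically increasing in their endpoints \cite{AJRS}.
\item[(L4)] Rescaled exponential last passage percolation (LPP) in the plane converges to $\fL$, together with its geodesics \cite{DV}. Under the same scaling, LPP on the cylinder converges to the continuous field $\fL^{\rm per}$ \cite{ACS}. We use only finite-dimensional convergence, on the cylinder whose axis is the diagonal. For fixed time and level, the upper tail bounds of \cite{LR} show that a rescaled planar passage time with displacement $x$ exceeds that level with probability at most $Ce^{-c|x|}$, uniformly in the scaling parameter.
\end{itemize}

Fix a small $\delta>0$. Call a pair $\varphi,\varphi'\in C(\T)$ with zero averages \emph{good} if both have $\frac25$-H\"older seminorm at most $\delta^{-1/100}$, and $\varphi+\varphi'$ has oscillation at least $\delta^{1/20}$. Let $x_0$ minimise $\varphi+\varphi'$. Recalling \eqref{e:free}, put
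\begin{align*}
\sF^\theta&=\sF^\theta_{\delta/\theta}(\varphi,\varphi')+c_\theta\delta,\\
\sF^\infty&=\max_{x,y\in\T}\{\varphi(x)+\fL^{\rm per}(x,0;y,\delta)+\varphi'(y)\},\\
\sF^\R&=\max_{x\in\R,\ y\in[x_0,x_0+1]}\{\varphi(x)+\fL(x,0;y,\delta)+\varphi'(y)\}.
\end{align*}

\begin{lem}\label{l:short}
There is a constant $C$ such that, for all small $\delta$, all good pairs and all bounded continuous nondecreasing $\chi$,
\[
\limsup_{\theta\to\infty}|\E\chi(\sF^\theta)-\E\chi(\sF^\R)|+|\E\chi(\sF^\infty)-\E\chi(\sF^\R)|\le C\delta^{10}\|\chi\|_\infty .
\]
\end{lem}

\begin{proof}
By translation invariance we take $x_0=0$.

\emph{Upper bound for $\sF^\theta$.} Lift the polymer paths to the line, with final point in $[0,1]$. Let $\sF^{\theta,\R}$ be the free energy of the same paths in a non-periodic white noise. Mollify both noises in space with the same nonnegative kernel. If the covariance on the line is $\varrho(x-y)$, the periodic one is $\sum_{j\in\Z}\varrho(x-y+j)\ge\varrho(x-y)$.

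Kahane's inequality \cite{K} states that increasing the covariance of a Gaussian field increases the expectation of any convex function of its integrated Wick exponential. Apply it to $z\mapsto\exp(-ze^{-\theta a})$ and remove the mollification. If $\mathsf g$ is an independent standard Gumbel variable, the result reads
\[
\mathbb P(\sF^{\theta,\R}+\mathsf g/\theta\le a)\le\mathbb P(\sF^\theta+\mathsf g/\theta\le a)\qquad\text{for all }a\in\R .
\]
By (L2), $\sF^{\theta,\R}\to\sF^\R$ in law. Hence $\limsup\E\chi(\sF^\theta)\le\E\chi(\sF^\R)$.

\emph{Upper bound for $\sF^\infty$.} We use a covering argument familiar from percolation, see \cite{BS}. A lifted LPP path visits at most one lift of each site of the cylinder. Condition on all weights except those at the lifts of one site. The maximal weight of a finite family of lifted paths, with boundary terms, then has the form $\max(a_0,\max_j(a_j+\omega_j))$. This is stochastically larger for independent $\omega_j$ than for equal ones. Treating the sites one at a time shows that the planar maximum dominates the periodic one.

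Restrict the endpoints to a finite subset of $\T$ and pass to the limit by (L4). The tail bound in (L4) discards large winding numbers. Letting the subset become dense gives $\E\chi(\sF^\infty)\le\E\chi(\sF^\R)$.

\emph{Lower bounds.} Let $r=\delta^{1/4}$ and $I=[r,1-r]$. On the event in (L1), we have $\sF^\R\ge\max(\varphi+\varphi')-\delta^{3/10}$, and every maximiser satisfies $|x-y|\le r$. If a maximiser lies outside $I^2$, both its coordinates are within $2r$ of the same integer. Its value is then at most $\min(\varphi+\varphi')+C\delta^{9/100}$, which is impossible for a good pair. So the maximum is attained in $I^2$.

On the same event, the geodesics from $(r,0)$ to $(r,\delta)$ and from $(1-r,0)$ to $(1-r,\delta)$ stay in $(0,1)$. Indeed, reaching $0$ or $1$ costs at least $r^2/4\delta$.

Couple the periodic and non-periodic noises so that they agree on the strip over $(0,1)$. By (L3) and Markov's inequality, for large $\theta$ and outside an event of probability $O(\delta^{10})$, each of the two corresponding polymers leaves the strip with quenched probability at most $1/4$. By monotonicity, every polymer with endpoints in $I$ then stays in the strip with quenched probability at least $1/2$. The partition function of the paths that stay depends only on the noise in the strip. Thus $Z_{\delta/\theta}\ge\frac12Z^\R_{\delta/\theta}$ on $I^2$. By (L2),
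\[
\liminf_{\theta\to\infty}\E\chi(\sF^\theta)\ge\E\chi(\sF^\R)-C\delta^{10}\|\chi\|_\infty .
\]
For LPP we couple the weights in the same way. By (L4) and the ordering of geodesics, periodic passage times dominate planar ones on $I^2$, outside an event of asymptotic probability $O(\delta^{10})$. Passing to the limit on finite sets of endpoints gives the same lower bound for $\sF^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:SBE}]
Let $P^\infty_t$ be the semigroup of $\nabla\mathfrak h$, a contraction on $\cH$. Formula \eqref{e:kernel} holds for $P_\delta^\infty\cK^0_\infty$, with the kernel $\Gamma_\delta^\infty$ defined from $\sF^\infty$ as in \eqref{e:free}.

The pair $(\varphi_*,\varphi_*)$ is good for small $\delta$. For a good pair, (L1) and Lemma~\ref{l:short} show that $|\sF^\theta|$ and $|\sF^\infty|$ exceed $\delta^{-1}$ with asymptotic probability $O(\delta^{10})$. Apply the lemma to the truncation at $\pm\delta^{-1}$, and use the deterministic bound stated after \eqref{e:free}. We obtain
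\[
\limsup_{\theta\to\infty}|\Gamma^\theta_{\delta/\theta}-\Gamma^\infty_\delta|(\varphi,\varphi')\le C\delta^9\qquad\text{for every good pair}.
\]
By Fernique's theorem and the Brownian small ball bound, $(h_\zeta,h_{\zeta'})$ is good with probability $1-O(\delta^{10})$. Both kernels are bounded by $\|h_\zeta\|_\infty+\|h_{\zeta'}\|_\infty+2$. Fatou's lemma for the Hilbert--Schmidt norm, together with $Q_\theta\to Q_\infty$, now gives
\[
\limsup_{\theta\to\infty}\|(P^\theta_{\delta/\theta}-P^\infty_\delta)Q_\theta\|\le C\delta^2 .
\]
Take $\delta=t/n$. Since $Q_\theta$ commutes with $P^\theta$,
\[
(P^\theta_{t/\theta}-P^\infty_t)Q_\theta=\sum_{i=0}^{n-1}P^\infty_{i\delta}\,(P^\theta_{\delta/\theta}-P^\infty_\delta)\,Q_\theta\,P^\theta_{(n-1-i)\delta/\theta}.
\]
The norm of the left side has upper limit at most $Ct^2/n$ for every large $n$, so it tends to zero. As $Q_\infty$ has dense range in $\cH_0$ and constants are preserved, $P^\theta_{t/\theta}\to P^\infty_t$ strongly on $\cH$. Both processes are stationary and Markov, with the same one-time law. Their finite-dimensional distributions therefore converge.
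\end{proof}

\end{document}
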